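\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}

\newcommand{\CS}{{\mathcal S}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\CD}{{\mathcal D}}
\newcommand{\CJ}{{\mathcal J}}
\newcommand{\CA}{{\mathcal A}}
\newcommand{\BC}{{\mathbb C}}
\newcommand{\uc}{{\underline c}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\LG}{{\check G}}
\newcommand{\fF}{{\mathfrak F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Ch}{Ch}
\newcommand{\ev}{{\rm ev}}
\newcommand{\coev}{{\rm coev}}

\title[Cells and character sheaves for infinite Coxeter groups]
{On tensor categories attached to cells and character sheaves
for infinite Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

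\begin{document}

\begin{abstract}
We prove that for every Coxeter group of finite rank the simple modules over
the trace of the graded Hecke category are classified by the Drinfeld centers of
Lusztig's truncated convolution categories. This extends to infinite groups a
conjecture of Bezrukavnikov, Finkelberg and Ostrik on character sheaves. For a
loop group it gives a classification of graded tame character sheaves in terms
of commuting pairs in the Langlands dual group.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
G.~Lusztig~\cite{Lt} attached a tensor category $\CJ_\uc$ to a two-sided cell
$\uc$ of a Weyl group, finite or affine. Two things are done with these
categories in~\cite{BFO}. In the affine case, monodromy being allowed,
$\CJ_\uc$ is described in terms of a reductive subgroup $F_\uc$ of the dual
group. In the finite case it is conjectured (Conjecture~2 of {\em loc.~cit.})
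that the character sheaves belonging to $\uc$ form the Drinfeld center of
$\CJ_\uc$. The conjecture was proved in~\cite{BFO2} and~\cite{Ltr}. Its
analogue for unipotent representations of finite reductive groups is
in~\cite{Lun}; see also~\cite{R}.

The purpose of this paper is to prove such a statement for the affine cells, and
in fact for all cells in all Coxeter groups of finite rank. The arguments for
finite Weyl groups rely on the longest element, or on the geometry of a finite
dimensional group and the semisimplicity of the resulting complexes. None of this
is available for an infinite Coxeter group. The category $\CJ_\uc$ is then
usually infinite, its center need not be semisimple, and outside the affine case
there is no dual group to describe it.

\subsection{}
We now describe the results. Following~\cite{BFO}, \S6, we regard the passage
from the Hecke category to character sheaves as a {\em commutator functor}.
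There is a universal one. Its target $T$ is the horizontal trace of the graded
Hecke category, and we call the graded $T$-modules {\em graded character
sheaves}. The construction depends on a number $q\in\BC^\times$. The value
$q=1$ corresponds to conjugation, and a square root of a prime power
corresponds to conjugation twisted by Frobenius.

Our main result is Theorem~\ref{main}, a decomposition theorem in $T$. It says
that, modulo the lower cells, every indecomposable object $B_x$, $x\in\uc$,
splits in $T$ into an explicit sum of shifted {\em truncated inductions}. These
have no morphisms of negative degree, and their morphisms of degree zero are
those of the trace of $\CJ_\uc$.

From this we deduce Theorem~\ref{class}. Every simple graded character sheaf
belongs to a unique two-sided cell $\uc$, and the ones belonging to $\uc$ are in
bijection with the simple objects of the center of $\Ind\CJ_\uc$. We also
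compute their multiplicities in $B_x$ for $x\in\uc$. The answer does not depend
on $q$.

For a loop group we combine this with the affine half of~\cite{BFO}
(Theorem~\ref{loop}). In the unipotent case the simple objects correspond to
the conjugacy classes of pairs $(g,\sigma)$, where $g$ is an element of the dual
group and $\sigma$ is an irreducible algebraic representation of its
centralizer. In Lusztig's parameters for the unipotent almost characters of a
$p$-adic group~\cite{Lal}, $\sigma$ is a representation of the group of
components; here all $\sigma$ occur.

\subsection{}
The proof rests on the relative hard Lefschetz theorem. The Lefschetz operator
acts in the middle of a product $XY$. A commutator functor identifies $XY$ with
$YX$ and moves the operator to the end of the product, where it respects every
direct sum decomposition.

The use of the Lefschetz operator to identify the two extreme summands of $XY$
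comes from Elias and Williamson~\cite{EW2}. For finite Coxeter groups it is shown
in~\cite{MMMTZ} that a distinguished involution gives a separable Frobenius
algebra modulo lower cells, and our idempotents are modelled on its separability
idempotent. For affine groups see also~\cite{MMV}. The twisted horizontal trace
is taken from~\cite{BPW}, and its derived version for Soergel bimodules
is studied in~\cite{GHW}. The centers of $\CJ_\uc$ for finite cells are studied
in~\cite{RT}.

The trace of the affine Hecke category is described by coherent sheaves
in~\cite{BNP} and~\cite{Z}. He, Heleodoro and Zhu~\cite{HHZ} identify it with
tame character sheaves on the loop group, and classify the simple objects on the
unit Newton stratum, to which they reduce the other strata. Our classification
uses cells in place of Newton strata and treats the whole trace at once.

\subsection{}
Let us say what is not done here. We work with the graded Hecke category, and we
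do not compare our classification with that of the $\ell$-adic sheaves
in~\cite{HHZ}. The grading can be removed when $q$ is not a root of unity
(Proposition~\ref{ungr}), but we do not remove it for $q=1$. For $w$ outside the
cell of a character sheaf we bound the degrees in which it occurs in $B_w$, but
we do not compute the multiplicities.

\section{Truncated convolution}

\subsection{Hecke categories}\label{axioms}
All categories are $\BC$-linear. In a {\em graded} monoidal category the spaces
$\Hom(X,Y)=\bigoplus_k\Hom^k(X,Y)$ are graded, composition and tensor product
add degrees, and the interchange law holds without signs. We write $XY$ for the
tensor product of objects. The shift $X(i)$ is an object isomorphic to $X$ by an
isomorphism of degree $-i$. For $h=\sum m_iv^i\in{\mathbb N}[v,v^{-1}]$ we put
$X^{\oplus h}=\bigoplus X(i)^{\oplus m_i}$. The sign $\simeq$ between objects
denotes an isomorphism of degree zero.

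Let $W$ be a Coxeter group of finite rank or an extended affine Weyl group. Let
$h_{x,y,z}$ be the structure constants of the Kazhdan--Lusztig basis of its Hecke
algebra with equal parameters. We consider an additive graded monoidal category
$\CS$ with objects $B_w$, $w\in W$, such that every object is a finite direct sum
of shifts of the $B_w$. A direct sum of unshifted $B_w$ is called {\em perverse}.
Thus every object $P$ has a {\em decomposition}: perverse objects $M_i$ and
morphisms $j_i:M_i\to P$, $p_i:P\to M_i$ of degrees $i$, $-i$, with
$p_ij_k=\delta_{ik}$ and $\sum j_ip_i=1$. We call $\CS$ a {\em Hecke category}
if the following conditions hold.

\smallskip
(H1) $\Hom^k(B_x,B_y)=0$ for $k<0$, and $\dim\Hom^0(B_x,B_y)=\delta_{xy}$.

(H2) $B_1=\one$, and $B_xB_y\simeq\bigoplus_zB_z^{\oplus h_{x,y,z}}$.

(H3) $B_{w^{-1}}$ is both left and right dual to $B_w$, with evaluation and
coevaluation of degree zero.

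(H4) There is $\rho\in\End^2(\one)$ such that for a decomposition of any
$B_xB_y$ and any $i\ge0$ the morphism
$p_i(1\otimes\rho^i\otimes1)j_{-i}:M_{-i}\to M_i$ is invertible.

\smallskip
By (H1), condition (H4) does not depend on the decomposition.

\subsection{Example}
For any Coxeter group of finite rank, take the complexification of the category
of Soergel bimodules for the real realization used in~\cite{EW1}. Conditions
(H1) and (H2) are Soergel's conjecture, proved there, together with Soergel's
formula for morphisms. Condition (H3) comes from the self-duality of the
bimodules $B_s$. Condition (H4), for a dominant regular $\rho$, is the main
theorem of~\cite{EW2}. A second example is given in~\ref{mon}.

\subsection{Cells}
Lusztig's $a$-function is bounded~\cite{CH}, and the positivity properties hold
by~\cite{EW1}. So the results of~\cite{Lb}, Chapters 14, 15 and 18, apply to
$W$; for extended affine Weyl groups see~\cite{BFO},~4.3. Let $t_w$ be the
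basis of the asymptotic ring. We use the following facts.

\smallskip
(C1) $h_{x,y,z}$ is invariant under $v\mapsto v^{-1}$ and has degree at most
$a(z)$. If its degree equals $a(z)$, then $x\sim_Ly^{-1}$ and $x,y,z$ lie in one
two-sided cell. The function $a$ is constant on two-sided cells and increases
strictly when we pass to a strictly lower cell.

(C2) If $h_{x,y,z}\ne0$ and $x,y,z$ lie in one two-sided cell, then $z\sim_Rx$
and $z\sim_Ly$.

(C3) A left cell $\Gamma$ contains a unique distinguished involution $d$. For
$y\in\Gamma$ we have $t_yt_d=t_y$ and $t_dt_{y^{-1}}=t_{y^{-1}}$, and $t_d$
occurs in $t_{y^{-1}}t_y$. A left cell and a right cell in the same two-sided
cell always meet.

\smallskip
We fix a two-sided cell $\uc$ and put $a=a(\uc)$, $\lambda=\rho^a$. An object
is {\em lower} if it is a sum of shifts of $B_w$ with $w<_{LR}\uc$. Let $\CC$ be
the quotient of $\CS$ by the morphisms which factor through lower objects. It is
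a graded monoidal category, and (H1) still holds for the $B_w$ which are not
lower. Let $\CC_\uc\subset\CC$ consist of the sums of shifts of $B_x$,
$x\in\uc$. It is stable under duality and under multiplication by $\CC$ on either
side. Let $\CJ=\CJ_\uc$ be the semisimple category of perverse objects of
$\CC_\uc$, with the morphisms of degree zero.

\subsection{The extreme summands}\label{extreme}
We write $\lambda_{X|Y}=1_X\otimes\lambda\otimes1_Y$; this morphism commutes
with every $f\otimes g$. For $X,Y\in\CJ$ choose a decomposition of $XY$ in
$\CC$. By (C1), $M_i=0$ for $|i|>a$. Using (H4) we define
$$X\bullet Y=M_{-a},\qquad \iota=\iota_{X,Y}=j_{-a},\qquad
\pi=\pi_{X,Y}=(p_a\lambda_{X|Y}j_{-a})^{-1}p_a.$$
Both $\iota:X\bullet Y\to XY$ and $\pi:XY\to X\bullet Y$ have degree $-a$, and
\begin{equation}\label{lef}
\pi\,\lambda_{X|Y}\,\iota=1.
\end{equation}
For $Z,X',Y'\in\CJ$, condition (H1) gives the following universal properties.

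\smallskip
(U1) A morphism $Z\to XY$, or $XY\to Z$, of degree $<-a$ is zero. A morphism of
degree $-a$ is uniquely of the form $\iota f$, respectively $f\pi$, with $f$ in
$\CJ$.

(U2) A morphism $XY\to X'Y'$ of degree $<-2a$ is zero. A morphism $h$ of degree
$-2a$ is uniquely of the form $\iota f\pi$ with $f$ in $\CJ$, namely
$f=\pi\lambda_{X'|Y'}h\lambda_{X|Y}\iota$.

\smallskip
We define $f\bullet g$ by $(f\otimes g)\iota=\iota(f\bullet g)$. Then also
$\pi(f\otimes g)=(f\bullet g)\pi$, as one sees by composing with
$\lambda_{X|Y}\iota$.

The morphisms $(\iota\otimes1)\iota$ and $(1\otimes\iota)\iota$ are both universal
among the morphisms of degree $-2a$ from an object of $\CJ$ to $XYZ$. This gives
an associativity constraint for $\bullet$, and the pentagon follows from the
same property for four factors. We omit the constraint from the notation. Then
\begin{equation}\label{ass}
(\iota\otimes1)\iota=(1\otimes\iota)\iota,\qquad
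\pi(\pi\otimes1)=\pi(1\otimes\pi).
\end{equation}
To see the second equality, note that its two sides are universal among the
morphisms of degree $-2a$ from $XYZ$ to $\CJ$. By~\eqref{lef}, both become the
identity when composed with the two middle operators $\lambda$ and the morphism
in the first equality. In particular $\bullet$ is Lusztig's truncated
convolution, which is defined by the top perverse cohomology.

We also have the Frobenius relations
\begin{equation}\label{frob}
(\pi_{X,Y}\otimes1)(1\otimes\iota_{Y,Z})=\iota\pi,\qquad
(1\otimes\pi_{Y,Z})(\iota_{X,Y}\otimes1)=\iota\pi.
\end{equation}
Indeed, the first left hand side has degree $-2a$. By (U2) it equals
$\iota f\pi$, where
$f=\pi(\pi\otimes1)(1\otimes\lambda\otimes1\otimes\lambda\otimes1)
(1\otimes\iota)\iota$. This is the identity by~\eqref{lef} and~\eqref{ass}. The
second relation is symmetric.

\subsection{Units and duals}
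Let $d$ be the distinguished involution of a left cell $\Gamma\subset\uc$, and
fix an isomorphism $B_d\bullet B_d\simeq B_d$. By (C1) and (C3), the functor
$-\bullet B_d$ is an autoequivalence of the subcategory spanned by $\Gamma$ and
kills the other simple objects. The same holds for $B_d\bullet-$ and
$\Gamma^{-1}$. Hence, for a finite set $D$ of distinguished involutions in $\uc$,
the $B_x$ whose left and right cells meet $D$ span a monoidal category with unit
$\bigoplus_{d\in D}B_d$ (\cite{EGNO}, 2.1, 2.2). The category $\CJ$ is the union
of these. We omit the unit constraints too. For $D=\{d\}$ we get the category
$\CJ_\Gamma$ spanned by $\Gamma\cap\Gamma^{-1}$.

These categories are rigid, cf.~\cite{EW2}, \S5. Here is a proof in our notation.
Let $Y=B_y$, $Y'=B_{y^{-1}}$, and let $E,E'$ be the simple units with
$E\bullet Y=Y=Y\bullet E'$. By (U1) there are $\gamma:E\to Y\bullet Y'$ and
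$\delta:Y'\bullet Y\to E'$ with
$$\iota\gamma=(\pi_{E,Y}\otimes1)(1\otimes\coev),\qquad
\delta\pi=(\ev\otimes1)(1\otimes\iota_{Y,E'}).$$
By~\eqref{frob} and (H3),
$$\iota(1\bullet\delta)(\gamma\bullet1)\pi=(1\otimes\delta\pi)(\iota\gamma\otimes1)
=(\pi_{E,Y}\otimes1)(1\otimes\iota_{Y,E'})=\iota\pi.$$
So $(1\bullet\delta)(\gamma\bullet1)=1$. The other zigzag is then a nonzero
idempotent endomorphism of the simple object $Y'$, so it is the identity as well.

\section{Commutator functors}

\subsection{The trace}
We fix $q\in\BC^\times$. For a graded monoidal category $\CD$, the graded
category $T(\CD)$ has the same objects as $\CD$. Its morphisms from $X$ to $Y$
are spanned by symbols $[Z,f]$, where $Z\in\CD$ and $f\in\Hom(ZX,YZ)$. The
symbols are linear in $f$, have the degree of $f$, and satisfy the relations
\begin{equation}\label{rel}
[Z,\,f(u\otimes1_X)]=q^k\,[Z',\,(1_Y\otimes u)f]
\qquad\text{for }u\in\Hom^k(Z,Z'),\ f:Z'X\to YZ.
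\end{equation}
The composition is
$$[Z',g]\circ[Z,f]=[Z'Z,\,(g\otimes1_Z)(1_{Z'}\otimes f)].$$
A morphism $f$ of $\CD$ gives the morphism $[\one,f]$, which we again denote by
$f$. We also have the {\em rotations}
$$R_{X,Z}=[Z,1_{ZXZ}]:\ XZ\to ZX.$$
If $\ev:Z^*Z\to\one$, $\coev:\one\to ZZ^*$ is a duality of degree zero, then
$R_{X,Z}$ is invertible, with inverse $[Z^*,(1_X\otimes\coev)(\ev\otimes1_X)]$.
This follows from~\eqref{rel} with $u=\ev$ and $u=\coev$.

\subsection{Character sheaves}
Put $T=T(\CS)$. A {\em graded character sheaf} is a graded $T$-module, that is, a
contravariant linear functor $L$ from $T$ to graded vector spaces under which a
morphism of degree $k$ raises degrees by $k$. They form an abelian category
$\Ch$. A module extends uniquely to shifts and to direct summands of objects.

Let us explain the name; this paragraph is not used in the proofs. The rotations
make $\CS\to T$ a commutator functor in the sense of~\cite{BFO}, \S6, twisted by
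$q$, and it is the universal one~\cite{BPW}. For a reductive group $G$, the
functor $\Gamma^G$ of~\cite{BFO} is a commutator functor. So a character sheaf on
$G$ gives a module, which sends $X$ to its graded multiplicity space in
$\Gamma^G(X)$. In general, the morphisms in the derived trace of $\CS$ are cyclic
bar complexes~\cite{GHW}. They lie in nonpositive cohomological degrees and have
$H^0$ equal to the morphisms of $T$. Thus $\Ch$ is the heart of a $t$-structure
on the graded dg modules over the derived trace.

\subsection{The trace of $\CJ$}
The same definition gives an ungraded category $T(\CJ)$, which does not depend
on $q$. Its morphism spaces are
$\bigoplus_{z\in\uc}\Hom(B_z\bullet X,Y\bullet B_z)$. A morphism $f:X\to Y$ of
$\CJ$ gives the morphism $[E,f]$, where $E$ is a sufficiently large unit. Since
$\CJ$ is semisimple, a $T(\CJ)$-module has the form $X\mapsto\Hom(X,K)$ for an
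ind-object $K$ of $\CJ$. We denote the category of these modules by $Z(\CJ)$.
The notation is justified by the following standard fact
(cf.~\cite{BFO}, Proposition~5, and~\cite{PSV}).

\begin{Prop}\label{center}
For any left cell $\Gamma\subset\uc$, the category $Z(\CJ)$ is equivalent to the
Drinfeld center of $\Ind\CJ_\Gamma$. If $\uc$ contains finitely many left cells,
it is also equivalent to the Drinfeld center of $\Ind\CJ$.
\end{Prop}

\begin{proof}
Let $\CD$ be a rigid semisimple monoidal category. By duality and the Yoneda
lemma, an action of the symbols $[Z,f]$ on $\Hom(-,K)$, compatible with the
morphisms of $\CD$, is the same as a family of morphisms
$c_Z:K\bullet Z\to Z\bullet K$ natural in $Z$. It is a module structure exactly
when $c$ is multiplicative and $c_\one=1$. By rigidity such $c_Z$ are
invertible. So $T(\CD)$-modules form the center of $\Ind\CD$.

It remains to compare $T(\CJ)$ with $T(\CJ_\Gamma)$. For $X,Y\in\CJ_\Gamma$, the
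space $\Hom(B_z\bullet X,Y\bullet B_z)$ is zero unless
$z\in\Gamma\cap\Gamma^{-1}$. So $T(\CJ_\Gamma)$ is a full subcategory. Let
$x\in\uc$ lie in the left cell $\Gamma'$, and choose
$y\in\Gamma^{-1}\cap\Gamma'$. By (C3), $B_x$ is a summand of
$B_x\bullet B_{y^{-1}}\bullet B_y$. A rotation identifies the latter with
$B_y\bullet B_x\bullet B_{y^{-1}}\in\CJ_\Gamma$. Hence the two categories have
the same modules.
\end{proof}

\subsection{Passing to a cell}
\begin{Lem}\label{quot}
{\rm (a)} $T(\CC)$ is the quotient of $T$ by the ideal of morphisms which factor
through lower objects.

{\rm (b)} If $X$ or $Y$ lies in $\CC_\uc$, then the space of morphisms from $X$
to $Y$ in $T(\CC)$ is unchanged when we allow only $Z,Z'\in\CJ$ in the symbols
and in the relations~\eqref{rel}, with $u$ still of any degree.
\end{Lem}

\begin{proof}
(a) The kernel of $T\to T(\CC)$ is spanned by the $[Z,f]$ such that $f$ factors
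in $\CS$ through a lower object. A composition in $T$ through a lower object $D$
has this form, because its representative factors through $Z'DZ$. Conversely, let
$f=f_2f_1$ with $f_1:ZX\to D$ and $f_2:D\to YZ$. Take a duality
$\coev:\one\to Z^\vee Z$, $\ev:ZZ^\vee\to\one$. Then $[Z,f]$ is the composition
of $[Z,(1\otimes\coev)f_1]:X\to DZ^\vee$ with the morphism
$(1\otimes\ev)(f_2\otimes1):DZ^\vee\to Y$, and $DZ^\vee$ is lower.

(b) By duality, $\Hom(Z'X,YZ)=\Hom(Z',\Theta Z)$, where $\Theta Z=YZX^*$. The
functor $\Theta$ takes $\CC$ to $\CC_\uc$. In these terms the symbols are $[Z,f]$
with $f:Z\to\Theta Z$, and the relations read $[Z,fu]=q^k[Z',\Theta(u)f]$.
Consider the assignment
$$[Z,f]\mapsto q^{\deg f}[\Theta Z,\Theta f].$$
It takes each relation to a multiple of a relation between objects of $\CC_\uc$.
The two sides are equal in $T(\CC)$, by the relation with $u=f$. For
$Z\in\CC_\uc$ that relation involves only objects of $\CC_\uc$. So we may
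restrict $Z,Z'$ to $\CC_\uc$. Every object of $\CC_\uc$ is a finite sum of
shifts of objects of $\CJ$, so we may restrict them to $\CJ$.
\end{proof}

From now on $T^k(X,Y)$ denotes the morphisms of degree $k$ in $T(\CC)$. Let
$X,Y\in\CJ$. By Lemma~\ref{quot}(b) and (U2), $T^k(X,Y)=0$ for $k<-2a$. In a
relation~\eqref{rel} of total degree $-2a$ we have $\deg u\ge0$ and
$\deg f\ge-2a$, so $\deg u=0$. Hence we obtain an isomorphism
\begin{equation}\label{flat}
\Hom_{T(\CJ)}(X,Y)\ \widetilde\longrightarrow\ T^{-2a}(X,Y),\qquad
\varphi=[Z,f]\ \mapsto\ \varphi^\flat=[Z,\iota f\pi].
\end{equation}

\section{Truncated induction}

\subsection{}
Let $\widehat T$ be the graded category obtained from $T(\CC)$ by splitting the
idempotents of degree zero and adjoining shifts.

\begin{Thm}\label{main}
There is a functor $I:T(\CJ)\to\widehat T$ such that $I(X)$ is a shift of a
direct summand of $X$, and the following statements hold.

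{\rm (a)} For $X,Y\in\CJ$ we have $\Hom^k(I(X),I(Y))=0$ for $k<0$, and $I$
induces an isomorphism
$$\Hom_{T(\CJ)}(X,Y)\ \widetilde\longrightarrow\ \Hom^0(I(X),I(Y)).$$

{\rm (b)} Let $x\in\uc$, and let $d$ be the distinguished involution with
$d\sim_Rx$. Then in $\widehat T$
$$B_x\simeq\bigoplus_{z\in\uc}I(B_z)^{\oplus h_{x,d,z}}.$$

{\rm (c)} Let $w\in W$ and $X\in\CJ$. There are no nonzero morphisms between
$B_w$ and $I(X)$, in either direction, of degree $<-a$. If $w\notin\uc$, there
are none of degree $-a$.
\end{Thm}

The functor $I$ takes the place of the functor ${}^pH^{a}\Gamma^G$
of~\cite{BFO}. We construct it in~\ref{idem}, where we also prove (a) and (c).
Part (b) is proved in~\ref{blocks} and~\ref{dec}.

\subsection{The idempotents}\label{idem}
For an object $Y$ we write $\lambda_Y=\lambda\otimes1_Y$. These endomorphisms
commute with all morphisms of $\CC$, but not with all morphisms of $T(\CC)$.

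\begin{Lem}\label{comp}
For morphisms $\varphi:X\to Y$ and $\psi:Y\to Y'$ of $T(\CJ)$ we have
$$\psi^\flat\circ\lambda_Y\circ\varphi^\flat=q^a\,(\psi\varphi)^\flat.$$
\end{Lem}

\begin{proof}
Let $\varphi=[Z,f]$ and $\psi=[Z',g]$. Put $k=(g\bullet1)(1\bullet f)$, so that
$\psi\varphi=[Z'\bullet Z,k]$. In the representative of the left hand side,
$\lambda$ stands directly to the right of $Z'$, so it can be moved to the source.
The left hand side is therefore $[Z'Z,\,h\,(\lambda_{Z'|Z}\otimes1_X)]$, where
$$h=(\iota g\pi\otimes1_Z)(1_{Z'}\otimes\iota f\pi).$$
Apply~\eqref{frob} to the two middle factors of $h$, and then use the naturality
of $\iota,\pi$ and~\eqref{ass}. We get
$$h=(\iota\otimes1)\,\iota k\pi\,(1\otimes\pi)
=(1_{Y'}\otimes\iota_{Z',Z})\ \iota k\pi\ (\pi_{Z',Z}\otimes1_X).$$
Now use~\eqref{rel} with $u=\iota_{Z',Z}$, which has degree $-a$. The left hand
side becomes
$$q^a\,[Z'\bullet Z,\ \iota k\pi\,(\pi_{Z',Z}\lambda_{Z'|Z}\iota_{Z',Z}\otimes1_X)].$$
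By~\eqref{lef} this is $q^a(\psi\varphi)^\flat$.
\end{proof}

For a morphism $\varphi:X\to Y$ of $T(\CJ)$ put
$$\Phi(\varphi)=q^{-a}\lambda_Y\varphi^\flat\in T^0(X,Y).$$
By Lemma~\ref{comp}, $\Phi(\psi)\Phi(\varphi)=\Phi(\psi\varphi)$. So
$\eps_X=\Phi(1_X)$ is an idempotent. We define $I(X)$ to be its image, shifted so
that the projection $X\to I(X)$ has degree $-a$ and the inclusion $I(X)\to X$ has
degree $a$. Then $\Hom^k(I(X),I(Y))=\eps_YT^k(X,Y)\eps_X$, and we put
$I(\varphi)=\Phi(\varphi)$.

Let us prove (a). Write $e_Y=(1_Y)^\flat$, so that $\eps_Y=q^{-a}\lambda_Ye_Y$.
For $t\in T^k(X,Y)$ the morphism $e_Yt\eps_X$ has degree $k-2a$. If $k<0$ it is
zero, hence $\eps_Yt\eps_X=0$. If $k=0$ it equals some $\varphi^\flat$
by~\eqref{flat}, hence $\eps_Yt\eps_X=\Phi(\varphi)$. Finally $\Phi$ is
injective, because $e_Y\Phi(\varphi)=\varphi^\flat$ by Lemma~\ref{comp}.

Let us prove (c). For $Z\in\CJ$, the objects $ZB_w$ and $B_wZ$ of $\CC_\uc$ have
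decompositions with $|i|\le a$, and with $|i|<a$ if $w\notin\uc$, by (C1). So
Lemma~\ref{quot}(b) shows that $T^m(B_w,X)$ and $T^m(X,B_w)$ vanish for $m<-2a$,
and also for $m=-2a$ if $w\notin\uc$. A morphism $I(X)\to B_w$ of degree $k$ is
determined by its composition with the projection, which lies in
$T^{k-a}(X,B_w)$. A morphism $B_w\to I(X)$ of degree $k$ is determined by its
composition with the inclusion followed by $e_X$, which lies in
$T^{k-a}(B_w,X)$. This proves (c).

\subsection{Diagonal blocks}\label{blocks}
Let $d$ be the distinguished involution of a left cell $\Gamma\subset\uc$, and
put $E=B_d$.

\begin{Lem}\label{diag}
Let $Y\in\CC_\uc$ have a decomposition with all $M_i\in\CJ_\Gamma$. Let
$\alpha:EY\to Y$ and $\beta:Y\to EY$ be morphisms of $\CC$ of degree $-a$ with
$\alpha\lambda_{E|Y}\beta=1$. Then
\begin{align*}
p_m\alpha(1\otimes j_i)&=0\quad(m>i),& p_i\alpha(1\otimes j_i)&=l_i\pi,\\
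(1\otimes p_i)\beta j_m&=0\quad(m<i),& (1\otimes p_i)\beta j_i&=\iota\, l_i',
\end{align*}
where $l_i,l'_i$ are automorphisms of $M_i$. The same holds with $YE$ in place
of $EY$.
\end{Lem}

\begin{proof}
The two kinds of blocks have degrees $-a+i-m$ and $-a+m-i$. So (U1) gives the
formulas, with some endomorphisms $l_i,l'_i$. We have
$$1=p_i\alpha\lambda_{E|Y}\beta j_i
=\sum_mp_i\alpha(1\otimes j_m)\,\lambda_{E|M_m}\,(1\otimes p_m)\beta j_i.$$
Only the term $m=i$ survives, and it equals $l_il'_i$ by~\eqref{lef}. As
$\End^0(M_i)$ is finite dimensional, $l_i$ and $l_i'$ are invertible.
\end{proof}

\subsection{The decomposition}\label{dec}
We now prove (b). Let $X=B_x$, $E=B_d$, and $Y=XE$. Choose a decomposition
$(M_i,j_i,p_i)$ of $Y$ in $\CC$. By (C2), all $M_i$ lie in $\CJ_\Gamma$, where
$\Gamma$ is the left cell of $d$. Recall that $E\bullet X=X$ and $E\bullet E=E$.
Define
$$e=[E,\ (1_X\otimes\iota_{E,E})(\pi_{E,X}\otimes1_E)]\in T^{-2a}(Y,Y),
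\qquad P=q^{-a}\lambda_Ye.$$
We will show that $P$ is an idempotent and compute its image in two ways.

Let $R=R_{X,E}:XE\to EX$. Directly from the definitions,
$R\lambda_Y=\lambda_{E|X}R$. Using~\eqref{rel} with $u=\iota_{E,E}$, and
then~\eqref{frob}, we get
\begin{align*}
Re&=[EE,\ (1_{EX}\otimes\iota_{E,E})(1_E\otimes\pi_{E,X}\otimes1_E)]\\
&=q^a\,[E,\ (1_E\otimes\pi_{E,X}\otimes1_E)(\iota_{E,E}\otimes1_{XE})]\\
&=q^a\,[E,\ \iota_{E,X}\pi_{E,X}\otimes1_E]\ =\ q^a\,\iota_{E,X}\pi_{E,X}\,R.
\end{align*}
Therefore
$$RPR^{-1}=\lambda_{E|X}\,\iota_{E,X}\,\pi_{E,X}.$$
By~\eqref{lef} the right hand side is an idempotent, and
$\lambda_{E|X}\iota_{E,X}$ is an isomorphism of degree $a$ from $X$ to its
image. So $P$ is an idempotent, and there is an isomorphism of degree $a$ from
$X$ to the image of $P$.

Next we compute the blocks of $P$. Lemma~\ref{diag} applies on $EY$ to the pair
$\pi_{E,X}\otimes1_E$, $\iota_{E,X}\otimes1_E$. It applies on $YE$ to the pair
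$1_X\otimes\pi_{E,E}$, $1_X\otimes\iota_{E,E}$. We have
$$p_k\,e\,j_i=\sum_m\,[E,\ (p_k\otimes1)(1_X\otimes\iota_{E,E})j_m\circ
p_m(\pi_{E,X}\otimes1_E)(1\otimes j_i)].$$
By the lemma only the terms with $k\le m\le i$ survive. So $p_kej_i=0$ for
$k>i$, and $p_iej_i=[E,\iota g_i\pi]=g_i^\flat$ for an automorphism $g_i$ of
$M_i$. Since $\lambda_Y$ is block diagonal, $P$ is block triangular, with
diagonal blocks $\Phi(g_i)$.

As $P$ is an idempotent, so is each $\Phi(g_i)$. As $\Phi$ is injective and
multiplicative, $g_i$ is an idempotent in $T(\CJ)$. It is also invertible, so it
is the identity of $M_i$ in $T(\CJ)$. Thus the diagonal part of $P$ is
$D=\sum j_i\eps_{M_i}p_i$. The morphism
$$U=DP+(1-D)(1-P)=1+(2D-1)(P-D)$$
is unipotent and satisfies $UP=DU$. So the images of $P$ and $D$ are isomorphic.

Altogether we obtain an isomorphism from $X$ to $\bigoplus_iI(M_i)$ whose $i$-th
component has degree $a-i-a=-i$. This is the degree of $p_i$. So $B_x$ is built
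from the $I(B_z)$ with the same graded multiplicities as $B_xB_d$ is built from
the $B_z$, $z\in\uc$. By (H2) this is (b), and Theorem~\ref{main} is proved.
\qed

\section{Classification of character sheaves}

\subsection{}
Consider the graded character sheaves which vanish on the objects lower than
$\uc$. Let $\Ch_\uc$ be their Serre quotient by those which also vanish on all
$B_x$, $x\in\uc$. By Lemma~\ref{quot}(a), the graded spaces $L(I(X))$ are defined
for $L\in\Ch_\uc$. Let $\Ch_\uc^0$ be the full subcategory of those $L$ for which
these spaces are concentrated in degree zero. The formula
$$\Hom(X,\fF(L))=L(I(X)),\qquad X\in\CJ,$$
defines a functor $\fF:\Ch^0_\uc\to Z(\CJ_\uc)$. Part (a) of the next theorem
is the extension of Conjecture~2 of~\cite{BFO}.

\begin{Thm}\label{class}
Let $\CS$ be a Hecke category, for instance the category of Soergel bimodules
of a Coxeter group of finite rank, and let $q\in\BC^\times$.

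{\rm (a)} The functor $\fF:\Ch_\uc^0\to Z(\CJ_\uc)$ is an equivalence. Every
object of $\Ch_\uc$ has a canonical filtration, indexed by ${\mathbb Z}$, whose
subquotients are shifts of objects of $\Ch^0_\uc$.

{\rm (b)} For a simple graded character sheaf $L$, there is a unique minimal
two-sided cell on which $L$ does not vanish. This gives, together with $\fF$, a
bijection
$$\{\text{simple objects of }\Ch\}/\text{shift}\ \ \widetilde\longrightarrow\ \
\coprod_\uc\,\{\text{simple objects of }Z(\CJ_\uc)\}.$$

{\rm (c)} Let $L$ correspond to $(\uc,K)$, and let it be shifted so as to lie in
$\Ch^0_\uc$. For $x\in\uc$ and the distinguished involution $d\sim_Rx$ we have
$$L(B_x)\simeq\bigoplus_{z\in\uc}\Hom(B_z,K)^{\oplus h_{x,d,z}}.$$
In particular the components of $L(B_x)$ of degrees $\pm a(\uc)$ are isomorphic
to $\Hom(B_x,K)$. For $w\notin\uc$, the space $L(B_w)$ is concentrated in degrees
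$m$ with $|m|<a(\uc)$.
\end{Thm}

\begin{proof}
We use a standard fact about a full subcategory $\CA$ of a small graded
category. Restriction identifies the Serre quotient of the category of all
modules by those vanishing on $\CA$ with the category of $\CA$-modules. It gives
a bijection between the simple modules not vanishing on $\CA$ and the simple
$\CA$-modules.

(a) Let $\CA\subset\widehat T$ be the full subcategory formed by the $I(X)$,
$X\in\CJ$. Each of them is a shifted summand of an object of $\CC_\uc$. By
Theorem~\ref{main}(b), each object of $\CC_\uc$ is a finite sum of their shifts.
So, by Lemma~\ref{quot}(a), $\Ch_\uc$ is the category of graded $\CA$-modules.
By Theorem~\ref{main}(a), $\CA$ is nonnegatively graded and its degree zero part
is $T(\CJ)$. Hence the modules concentrated in degree zero are exactly the
$T(\CJ)$-modules. Moreover, for each $k$ the components of degree $\ge k$ of an
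$\CA$-module form a submodule. This proves (a). It also shows that a simple
$\CA$-module is concentrated in one degree.

(b) A minimal cell $\uc$ exists because the $a$-function is bounded. Suppose that
$\uc'\ne\uc$ is another one, and let $L$ be nonzero on $B_x$ and $B_{x'}$, where
$x\in\uc$ and $x'\in\uc'$. As $L$ is simple, some morphism
$[Z,f]:B_x\to B_{x'}$ acts nontrivially on it. Put $V=ZB_x$ and $V'=B_{x'}Z$.
The morphism $f:V\to V'$ equals
$$V\xrightarrow{1\otimes\coev}VV^\vee V\xrightarrow{1\otimes1\otimes f}
VV^\vee V'\xrightarrow{\ev\otimes1}V'.$$
The summands of $VV^\vee V'$ lie in cells which are $\le_{LR}\uc$ and
$\le_{LR}\uc'$. The cells $\uc,\uc'$ are incomparable, so these summands are
lower than $\uc$. By Lemma~\ref{quot}(a), $[Z,f]$ acts by zero, a contradiction.

The simple modules with minimal cell $\uc$ are the simple $T(\CC)$-modules which
do not vanish on $\CA$. By the proof of (a) they correspond, up to shift, to the
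simple $T(\CJ)$-modules.

(c) The formula is Theorem~\ref{main}(b). Its components of degrees $\pm a$ are
given by the product $t_xt_d$. If $x\sim_Ld$, this product is $t_x$. Otherwise
it is zero, and so is $\Hom(B_x,K)$: indeed
$B_x=B_d\bullet B_x$ is isomorphic in $T(\CJ)$ to $B_x\bullet B_d=0$.

Let $w\notin\uc$. Since $L$ is simple, it is generated by the spaces $L(I(X))$,
which lie in degree zero. Nonzero morphisms $B_w\to I(X)$ have degree $>-a$ by
Theorem~\ref{main}(c). So $L(B_w)$ lies in degrees $>-a$. On the other hand, the
elements of $L$ killed by all morphisms with source in $\CA$ form a proper
submodule, which must be zero. So a nonzero element of $L(B_w)$ of degree $m$ is
taken to a nonzero element of degree zero by some morphism $I(X)\to B_w$ of
degree $-m$. By Theorem~\ref{main}(c) again, $m<a$.
\end{proof}

\subsection{Forgetting the grading}
Put $\tau_X=R_{\one,X}=[X,1_{XX}]$. It is an automorphism of $X$ in $T$.

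\begin{Prop}\label{ungr}
Suppose that $q$ is not a root of unity. Then forgetting the grading gives a
bijection from the simple objects of $\Ch$, up to shift, to the simple ungraded
$T$-modules on which some $\tau_X$ has an eigenvector. The latter include all
simple modules $L$ such that some $L(X)$ is nonzero and finite dimensional.
\end{Prop}

\begin{proof}
Let $t=[Z,f]:X\to Y$ have degree $k$. Then $t\tau_X=[ZX,f\otimes1_X]$ and
$\tau_Yt=[YZ,1_Y\otimes f]$. So~\eqref{rel} with $u=f$ gives
$t\tau_X=q^k\tau_Yt$. Hence $t$ takes the $\mu$-eigenspace of $\tau$ in a module
to the $q^k\mu$-eigenspace.

If an ungraded simple module has a nonzero $\mu$-eigenspace, it is therefore the
direct sum of its $q^m\mu$-eigenspaces, $m\in{\mathbb Z}$, and this is a grading.
Conversely, let $L$ be a simple graded module. The operator equal to $q^{-m}\tau$
in degree $m$ is an automorphism of $L$. It is a scalar, because the spaces
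$L(X)$ have countable dimension over $\BC$. So the grading of $L$ is its
decomposition into eigenspaces of $\tau$. It follows that every submodule is
graded, and that the ungraded module determines the grading up to shift.
\end{proof}

\subsection{Remark}
By (H1), the algebra of endomorphisms of $\one$ in $T$ is nonnegatively graded,
and its degree zero part has the basis $[B_w,1]$. By (H2) and~\eqref{rel}, this
part is the Hecke algebra of $W$ specialized at $v=q$. So the simple graded
character sheaves with $L(\one)\ne0$ correspond, up to shift, to the simple
modules over that algebra. Their classification depends on $q$ in general, for
example when $q$ is a root of unity. Theorem~\ref{class} shows that the
dependence disappears once all character sheaves are included.

\section{Applications to loop groups}

\subsection{The monodromic Hecke category}\label{mon}
We use the setting of~\cite{BFO} and identify $\overline{{\mathbb Q}}_l$ with
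$\BC$. Thus $G$ is an almost simple group with dual group $\LG$, and $\zeta$ is a
tame local system of finite order on the Cartan torus, viewed as a semisimple
element of $\LG$. We assume that its centralizer $\LG_\zeta$ is connected. This is
automatic if $\zeta=1$ or if $G$ is adjoint. The stabilizer $W$ of $\zeta$ in the
extended affine Weyl group is then the extended affine Weyl group attached to
$\LG_\zeta$.

We pass to the central extension of the loop group defined by the determinant
line bundle of the adjoint representation. Consider the complexes on it which are
$\zeta$-equivariant on both sides under the preimage of the Iwahori subgroup. Let
$B_w$, $w\in W$, be the simple perverse objects. They are the pullbacks of the
sheaves $j^\zeta_{w!*}$ of~\cite{BFO}. Let $\CS_\zeta$ consist of the direct sums
of their shifts, with the morphisms of the equivariant derived category. The
$B_w$ are parity complexes, and a convolution of even complexes is even;
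see~\cite{LY},~\cite{DLYZ}. To avoid Koszul signs, we take the even complexes,
which have no morphisms of odd degree, and adjoin the shifts formally. This does
not change the monoidal category of degree zero morphisms.

The category $\CS_\zeta$ is a Hecke category. Condition (H1) holds for simple
perverse sheaves, and (H2) is Proposition~3 of~\cite{BFO}. For (H3), the affine
flag variety is ind-projective, so the dual of an object is the Verdier dual of
its pullback under inversion. For (H4), take for $\rho$ a character of the
extended torus which defines an ample line bundle on the affine flag variety;
this is what the central extension is needed for. Then $1\otimes\rho\otimes1$ is
multiplication by the Chern class of a line bundle which is relatively ample for
the convolution morphism. So (H4) is the relative hard Lefschetz
theorem~\cite{BBD}.

Pullback to the central extension is monoidal and preserves simple perverse
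sheaves. Hence our categories $\CJ_\uc$ are the truncated convolution categories
${\mathcal C}_\zeta^\uc$ of~\cite{BFO}. We use two results from \S4.3 of that
paper; for $\zeta=1$ they are due to Lusztig and to~\cite{B},~\cite{BO}.

\smallskip
(i) The two-sided cells $\uc$ of $W$ are in bijection with the unipotent classes
$u(\uc)$ of $\LG_\zeta$.

(ii) (Corollary~2 of {\em loc.~cit.}) Let $F_\uc$ be the reductive quotient of
the centralizer of $u(\uc)$ in $\LG_\zeta$. For the canonical cell
$\Gamma_\uc\subset\uc$ there is a monoidal equivalence
$\CJ_{\Gamma_\uc}\simeq\Rep F_\uc$.

\smallskip
For $x\in\Gamma_\uc\cap\Gamma_\uc^{-1}$, let $V_x$ be the corresponding
irreducible representation of $F_\uc$.

\begin{Thm}\label{loop}
Let $\CS=\CS_\zeta$ and $q\in\BC^\times$.

{\rm (a)} For each two-sided cell $\uc$, the category $\Ch^0_\uc$ is equivalent to
the category of quasicoherent sheaves on $F_\uc$ equivariant under conjugation.

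{\rm (b)} The simple graded character sheaves, up to shift, are in bijection
with the $\LG_\zeta$-conjugacy classes of triples $(u,s,\sigma)$. Here
$u\in\LG_\zeta$ is unipotent, $s\in\LG_\zeta$ is semisimple and commutes with
$u$, and $\sigma$ is an irreducible algebraic representation of the centralizer
of $u$ and $s$ in $\LG_\zeta$.

{\rm (c)} The sheaf $L$ attached to $(u,s,\sigma)$ belongs to the cell $\uc$ with
$u\in u(\uc)$. For $x\in\Gamma_\uc\cap\Gamma_\uc^{-1}$, the components of $L(B_x)$
of degrees $\pm a(\uc)$ are isomorphic to $\Hom_{Z_{F_\uc}(s)}(V_x,\sigma)$.
\end{Thm}

\begin{proof}
Put $F=F_\uc$. By Theorem~\ref{class}(a), Proposition~\ref{center} and (ii),
$\Ch_\uc^0$ is the category of $T(\Rep F)$-modules. By the Peter--Weyl theorem,
$$\Hom_{T(\Rep F)}(V,V')=\bigoplus_{Z\ {\rm simple}}\Hom_F(Z\otimes V,V'\otimes Z)
=({\mathcal O}(F)\otimes\Hom(V,V'))^F,$$
and composition is given by multiplication of functions. So $T(\Rep F)$ is the
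category of the equivariant vector bundles $V\otimes{\mathcal O}_F$. As $F$ is
reductive, these are compact projective generators of the category of
equivariant quasicoherent sheaves. This proves (a).

A simple equivariant sheaf is coherent. Its support contains a closed conjugacy
class, that is, the class of a semisimple element $s$. Its restriction to this
class is a nonzero quotient, hence is the whole sheaf. So the simple sheaves
correspond to the conjugacy classes of pairs $(s,\sigma)$, with $\sigma$ an
irreducible representation of $Z_F(s)$. The morphisms from
$V\otimes{\mathcal O}_F$ to such a sheaf are $\Hom_{Z_F(s)}(V,\sigma)$.

Finally, the centralizer of $u$ in $\LG_\zeta$ is the semidirect product of $F$
and a unipotent group. So it has the same semisimple conjugacy classes as $F$.
The centralizer of $s$ in it is an extension of $Z_F(s)$ by a unipotent group,
and thus has the same irreducible algebraic representations as $Z_F(s)$. Now (b)
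and (c) follow from (i) and Theorem~\ref{class}(b),(c).
\end{proof}

\subsection{Remark}
For $\zeta=1$ we can combine $u$ and $s$ into the element $g=su$. The simple
objects then correspond to the conjugacy classes of pairs $(g,\sigma)$, where
$g\in\LG$ and $\sigma$ is an irreducible algebraic representation of $Z_\LG(g)$.
For $G$ adjoint and $\zeta$ arbitrary, the parameters are the commuting pairs
$(\zeta u,s)$ in $\LG$, with $s$ semisimple, together with an irreducible
algebraic representation of their centralizer.

\subsection{Example}
Let $G=SL_2$ and $\zeta=1$, so that $W$ is the infinite dihedral group and
$\LG=PGL_2$. The cell $\{1\}$ has $F_\uc=1$ and carries one simple object. The
other cell has $F_\uc=PGL_2$, and the centralizers of its semisimple elements are
$PGL_2$, $O_2$ and ${\mathbb G}_m$.

Consider first the parameters with $\sigma$ trivial on the identity component.
They form one family, indexed by the semisimple classes with $s^2\ne1$, and four
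further points: one for the cell $\{1\}$, one for $s=1$, and two for $s$ of
order $2$. This is the pattern of the irreducible representations of $W$, which
has four characters and one family of dimension two.

The remaining parameters are sorted by the extreme weight $n\ge1$ of $\sigma$,
and for each $n$ they are indexed by $\BC^\times$. These agree in number with
the nontrivial straight conjugacy classes of $W$, each taken with a character of
its centralizer ${\mathbb Z}$. So the list has the form one expects from the
Newton stratification of~\cite{HHZ}. It would be interesting to match the two
classifications in general.

\end{document}
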